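\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbf{C}}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Half{\mathcal{H}}
\newcommand\MM{\mathcal{M}}
\newcommand\Cusp{\mathcal{S}}
\newcommand\EE{\mathcal{E}}
\newcommand\PP{\mathcal{P}}
\newcommand\VV{\mathcal{V}}
\newcommand\bg{\mathbf{g}}
\newcommand\smat[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Products of Eisenstein series on noncongruence groups]{Products of Eisenstein series on noncongruence and nonarithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

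\begin{abstract}
Modular forms on congruence subgroups are known, by means of Hecke theory, to be linear combinations of products of at most two Eisenstein series. We show that neither the congruence property nor arithmeticity is needed for this. Every form of weight at least $11$ on a noncongruence subgroup of level $N$ is a combination of such products of the same level, and in weights at least $4$ a bounded multiple of the level suffices. In large weight, we prove an analog for every cofinite Fuchsian group with cusps, and we determine the span of the products exactly for every normal subgroup of finite index in a Hecke triangle group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset SL(2,\R)$ be a discrete group of finite covolume with at least one cusp. Write $\MM_k(\Gamma)$ for its space of holomorphic modular forms of weight $k$, and $\EE_k(\Gamma)$ for the span of the Eisenstein series. The products of at most two absolutely convergent Eisenstein series span the subspace
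\begin{equation}
\PP_k(\Gamma)=\EE_k(\Gamma)+\sum_{\substack{\ell+m=k\\ \ell,m\ge3}}\EE_\ell(\Gamma)\,\EE_m(\Gamma).
\end{equation}
For $\Gamma=SL(2,\Z)$, it follows from work of Rankin~\cite{Rankin} and Kohnen--Zagier~\cite{KZ} that $\PP_k=\MM_k$. Results of this kind for congruence subgroups, in some cases with factors of weight $1$ or $2$, are due to Borisov--Gunnells~\cite{BG} and Dickson--Neururer~\cite{DN}, who keep the level fixed, and to Westerholt-Raum~\cite{Raum} and Raum--Xia~\cite{RX}, who fix the weights of the factors and raise the level.

In these arguments, the inner product of a Hecke eigenform with a product of Eisenstein series is a product of two $L$-values, and one concludes from a nonvanishing theorem. A recent proof by Bachmann and van Ittersum~\cite{BvI} avoids $L$-functions, but applies only in level one. The Hecke operators of a noncongruence subgroup, however, see only its congruence forms~\cite{Berger}, and a nonarithmetic group has essentially no Hecke operators. The Fourier coefficients of the Eisenstein series are then hard even to compute~\cite{FF}. To our knowledge, the question of whether products of two Eisenstein series span has remained open for both classes of groups.

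In this article, we show that they do. Some care is needed in the formulation, because a subgroup of $SL(2,\Z)$ with a single cusp has, in even weight, only the Eisenstein series of level one. For subgroups of $SL(2,\Z)$, the right statement uses the level in the sense of Wohlfahrt~\cite{Wohlfahrt}. Theorem~\ref{thm:level} shows that
\[
\MM_k(\Gamma)\subset\PP_k(\Gamma\cap\Gamma(N))\qquad\text{for all }k\ge11
\]
whenever $\Gamma$ is a noncongruence subgroup of level $N$. The group on the right has the same level as $\Gamma$, and one factor in each product can be taken to be a classical Eisenstein series on $\Gamma(N)$. For an arbitrary Fuchsian group $\Gamma$ as above, Theorem~\ref{thm:general} gives one subgroup $\Gamma'$ of finite index with $\MM_k(\Gamma)\subset\PP_k(\Gamma')$ for all large $k$. Theorem~\ref{thm:normal} treats normal subgroups of the modular group and of the other Hecke triangle groups, without passing to a subgroup. There the only obstruction in large weight comes from automorphisms that fix every cusp. Our results in low weight, in Section~\ref{sec:low}, are less complete. For $4\le k\le10$ we must multiply the level by an absolute constant, and we prove nothing for $k=2,3$.

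The proofs use no Hecke operators and no $L$-functions. A cusp form $f$ orthogonal to all the products satisfies linear relations among infinitely many of its periods. We obtain these by unfolding both Eisenstein series at once, as Khuri-Makdisi and Raji~\cite{KMR} do for $\Gamma(N)$. We then assemble the relations for all $(\ell,m)$ into one functional equation for a derivative of the Eichler integral of $f$, restricted to the real line. After enough differentiation, the shortest geodesic between two cusps dominates this equation, and one step of the Euclidean algorithm turns it into a contraction. Eichler integrals on the real line have been studied by Zagier~\cite{Zagier} and Chamizo~\cite{Chamizo}, and contractions built on the Euclidean algorithm are familiar from the theory of Brjuno functions~\cite{MMY}.

\subsection*{Notation}
We write $z=t+iy$ for a point of the upper half plane $\Half$, and put $\mathbf e(z)=\exp(2\pi iz)$. The standard basis of $\R^2$ is $e_1,e_2$. To a nonzero column vector $v=(a,c)$ we attach the boundary point $[v]=a/c\in\R\cup\{\infty\}$ and the function $L_v(z)=a-cz$. If $\gamma\in SL(2,\R)$ has automorphy factor $J(\gamma,z)$, then
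\begin{equation}\label{eq:cov}
L_{\gamma v}(\gamma z)=J(\gamma,z)^{-1}L_v(z),\qquad (f|_k\gamma)(z)=J(\gamma,z)^{-k}f(\gamma z).
\end{equation}

A \emph{cusp vector} is a nonzero vector fixed by a nontrivial unipotent element of $\Gamma$. Its stabilizer $\Gamma_v$ is infinite cyclic. For $m\ge3$, the space $\EE_m(\Gamma)$ is spanned by the series
\begin{equation}
E_{m,\mathfrak a}(z)=\sum_{v\in\mathfrak a}L_v(z)^{-m},
\end{equation}
where $\mathfrak a$ runs over the $\Gamma$-orbits of cusp vectors. Thus $\EE_m(\Gamma)\subset\EE_m(\Gamma')$ when $\Gamma'$ has finite index in $\Gamma$. The majorant $y^{m/2}\sum_{v\in\mathfrak a}|L_v(z)|^{-m}$ converges locally uniformly, and grows at most polynomially at the cusps~\cite[Chapter~3]{Iwaniec}.

The Petersson product is $\langle f,g\rangle=\int_{\Gamma\backslash\Half}f\overline g\,y^{k-2}\,dt\,dy$. For $k\ge3$, the space $\MM_k(\Gamma)$ is the orthogonal direct sum of $\EE_k(\Gamma)$ and the space $\Cusp_k(\Gamma)$ of cusp forms~\cite[Section~2.6]{Miyake}. So if $\EE_k(\Gamma)\subset W\subset\MM_k(\Gamma)$, then $W=\MM_k(\Gamma)$ as soon as no nonzero cusp form is orthogonal to $W$. All our theorems are proved in this way. We always write $n=k-2$.

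\section{Main computation}

Fix $f\in\Cusp_k(\Gamma)$, and a set $\VV$ that is a finite union of $\Gamma$-orbits of cusp vectors.

\begin{definition}
An \emph{arc} is a pair $e=(v,w)\in\VV\times\VV$ for which $c_e=\det(v,w)$ is nonzero. Its reverse is $\bar e=(w,v)$, and its period polynomial is
\begin{equation}
P_e(x)=\int_{[w]}^{[v]}f(z)L_{w+xv}(z)^n\,dz=\sum_{r=0}^n p_r(e)x^r.
\end{equation}
For a $\Gamma$-stable set $\Omega\subset\VV\times\VV$, let $Y_\Omega$ be a set of representatives for the $\Gamma$-orbits of arcs in $\Omega$. For $\ell,m\ge3$ with $\ell+m=k$, put
\begin{equation}
E_{\ell,m,\Omega}=\sum_{(v,w)\in\Omega}L_v^{-\ell}L_w^{-m}\in\MM_k(\Gamma).
\end{equation}
We say that $f$ is \emph{orthogonal to $\Omega$} if it is orthogonal to all these forms.
\end{definition}

If $\Omega=\mathfrak a\times\mathfrak b$, then $E_{\ell,m,\Omega}=E_{\ell,\mathfrak a}E_{m,\mathfrak b}$. By~\eqref{eq:cov}, the quantities attached to an arc in this section do not change when $(\Gamma,f,e)$ is replaced by $(\gamma^{-1}\Gamma\gamma,f|_k\gamma,\gamma^{-1}e)$ with $\gamma\in SL(2,\R)$. Hence they depend only on the $\Gamma$-orbit of $e$, and we may compute them in the \emph{standard position} $v=e_1$, $w=(a,c)$, where $c=c_e$.

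For example, in standard position, integrate $\sum_{w\in\VV}|L_w(t+i)|^{-3}$ over a period of $\Gamma_{e_1}$. Each $\Gamma_{e_1}$-orbit of vectors $(a,c)$ with $c\ne0$ contributes $2|c|^{-3}$. It follows that
\begin{equation}\label{eq:conv}
\sum_{e\in Y_\Omega}|c_e|^{-3}<\infty.
\end{equation}

For $\Gamma(N)$, the next formula is contained in~\cite[Propositions 2.2 and 2.5]{KMR}, and the integral in its proof goes back to H.~Cohen (see~\cite[pp.~204--205]{KZ}). We need it for every $\Gamma$, so we include a proof.

\begin{proposition}\label{prop:unfold}
Let $\epsilon$ be the order of $\Gamma\cap\{\pm1\}$. Then, with absolute convergence,
\begin{equation}\label{eq:unfold}
\langle f,E_{\ell,m,\Omega}\rangle=\epsilon(-1)^\ell\pi(2i)^{-n}\sum_{e\in Y_\Omega}c_e^{1-k}p_{m-1}(e).
\end{equation}
\end{proposition}

\begin{proof}
The majorants of the Eisenstein series grow polynomially and $f$ decays exponentially, so we may integrate one $\Gamma$-orbit of $\Omega$ at a time. An orbit of proportional pairs sums to a multiple of an Eisenstein series of weight $k$, and contributes zero. An arc has trivial stabilizer, so its orbit contributes $\epsilon I$, where in standard position
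\[
I=(-c)^{-m}\int_0^\infty\int_{\R}f(z)\,(z-2iy-a/c)^{-m}\,y^n\,dt\,dy.
\]
For fixed $y$, the function $f$ is bounded above the line of integration. By the residue theorem, the integral over $t$ is $2\pi i\,y^nf^{(m-1)}(a/c+2iy)/(m-1)!$. Substitute $\zeta=a/c+2iy$ and integrate by parts $m-1$ times. There are no boundary terms, since both endpoints are cusps. We obtain
\[
I=(-c)^{-m}(-1)^{m-1}\pi(2i)^{-n}\binom n{m-1}\int_{a/c}^{i\infty}f(\zeta)(\zeta-a/c)^{\ell-1}\,d\zeta.
\]
Since $\zeta-a/c=-L_w(\zeta)/c$ and $L_v=1$, this equals $(-1)^\ell\pi(2i)^{-n}c^{1-k}p_{m-1}(e)$.
\end{proof}

We next split $P_e$ into two pieces, one for each end of the arc. For the rest of this section, fix an integer $j\ge2$, and assume that $k\ge2j+3$.

\begin{definition}
For an arc $e=(v,w)$ and $x\in\R$, put
\begin{equation}
\phi_e(x)=\int_{[w+xv]}^{[v]}f(z)L_{w+xv}(z)^n\,dz,\qquad g_e(x)=c_e^{\,j-n}\phi_e^{(j)}(x),
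\end{equation}
where the path is a geodesic. Let $\|f\|_j$ be the supremum of $|g_e(x)|$ over all arcs $e$ and all $x\in\R$.
\end{definition}

\begin{lemma}\label{lem:eichler}
These functions have the following properties.
\begin{enumerate}
\item The function $\phi_e$ is bounded and of class $C^j$. The value $g_e(x)$ depends only on $v$ and on the point $[w+xv]$.
\item The number $\|f\|_j$ is finite, and it vanishes only if $f=0$.
\item For $x\ne0$, we have $P_e(x)=\phi_e(x)-x^n\phi_{\bar e}(1/x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In standard position, let $\tilde f(z)=\int_z^{z+i\infty}f(\zeta)(z-\zeta)^n\,d\zeta$ be the Eichler integral of $f$. For $0\le r\le j$, its $r$th derivative is a constant multiple of $\int_0^\infty f(z+is)s^{n-r}\,ds$. Now $y^{k/2}|f|$ is bounded, $f$ decays exponentially as $y\to\infty$, and $n-r-k/2>-1$. By dominated convergence, these derivatives extend continuously to the real line. They are periodic and tend to zero at $i\infty$. We have $\phi_e(x)=c^n\tilde f((a+x)/c)$, and hence
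\begin{equation}\label{eq:g}
g_e(x)=\tilde f^{(j)}\Bigl(\frac{a+x}c\Bigr).
\end{equation}
This proves (1), and also the finiteness in (2), since $\Gamma\backslash\VV$ is finite. If $\tilde f^{(j)}$ vanishes on $\R$, then it vanishes on $\Half$ by the maximum principle, and so does $f=-\tilde f^{(n+1)}/n!$.

For (3), apply Cauchy's theorem to $fL_u^n\,dz$ on the ideal triangle with vertices $[u],[v],[w]$, where $u=w+xv$. The vertex $[u]$ causes no difficulty, because once it is moved to $\infty$ the integrand is $O(y^{-k/2})$. Since $u=x(v+x^{-1}w)$, the integral from $[u]$ to $[w]$ is $x^n\phi_{\bar e}(1/x)$.
\end{proof}

The functional equation involves the polynomial
\begin{equation}\label{eq:kappa}
\kappa(s)=\sum_{r=1}^j(-1)^r\binom jr\frac{(n-j+r)!}{(n-j)!}\,\frac{(1-s)^{r-1}}{(r-1)!}.
\end{equation}
On $[0,1]$ we have $|\kappa(s)|\le(n+1)^j-1$. In particular,
\begin{equation}\label{eq:K}
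K_{n,j}:=1+\int_0^1|\kappa(s)|\,ds\le k^j.
\end{equation}

\begin{proposition}\label{prop:fe}
Suppose that $f$ is orthogonal to $\Omega$, and put
\[
\alpha(x)=\sum_{e\in Y_\Omega}c_e^{-j-1}g_e(x),\qquad
\beta(x)=\sum_{e\in Y_\Omega}c_e^{-j-1}g_{\bar e}(x).
\]
Then, for all real $x\ne0$,
\begin{equation}\label{eq:fe}
\alpha(x)=(-x)^{n-2j}\Bigl[\beta(1/x)+\int_0^1\kappa(s)\beta(s/x)\,ds\Bigr].
\end{equation}
\end{proposition}

\begin{proof}
Both series converge uniformly by~\eqref{eq:conv}. Let $\psi_e$ be $\phi_e$ minus its Taylor polynomial of degree $j-1$ at $0$. By Lemma~\ref{lem:eichler}, we have $P_e(x)-\phi_e(x)=O(|x|^n)$, so this Taylor polynomial is $\sum_{r<j}p_r(e)x^r$. Apply this to $\bar e$ as well, and use $P_e(x)=-x^nP_{\bar e}(1/x)$. We find that
\[
\psi_e(x)-x^n\psi_{\bar e}(1/x)=\sum_{r=j}^{n-j}p_r(e)x^r.
\]
Multiply by $c_e^{1-k}$ and sum over $Y_\Omega$. As $j\ge2$, each coefficient on the right sums to zero, by Proposition~\ref{prop:unfold} with $m=r+1$. Hence
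\begin{equation}\label{eq:AB}
A(x)=x^nB(1/x),\quad\text{where}\quad A=\sum_ec_e^{1-k}\psi_e,\quad B=\sum_ec_e^{1-k}\psi_{\bar e}.
\end{equation}
These two series converge locally uniformly together with their first $j$ derivatives. Their derivatives of order less than $j$ vanish at $0$, while $A^{(j)}=\alpha$ and $B^{(j)}=(-1)^{n-j}\beta$.

By induction on the order of differentiation,
\[
\frac{d^j}{dx^j}\bigl(x^nB(1/x)\bigr)=\sum_{r=0}^j(-1)^{j-r}\binom jr\frac{(n-j+r)!}{(n-j)!}\,x^{n-2j+r}B^{(j-r)}(1/x).
\]
For $r\ge1$, Taylor's formula gives
\[
x^rB^{(j-r)}(1/x)=\int_0^1\frac{(1-s)^{r-1}}{(r-1)!}\,B^{(j)}(s/x)\,ds.
\]
Thus the $j$th derivative of~\eqref{eq:AB} is~\eqref{eq:fe}.
\end{proof}

\begin{corollary}\label{cor:ineq}
Suppose that $f$ is orthogonal to $\Omega$. Let $e\in Y_\Omega$, and put $\eta=\sum_{e'\in Y_\Omega,\,e'\ne e}|c_e/c_{e'}|^{j+1}$. Then, for all $x\in\R$,
\begin{equation}
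|g_e(x)|\le\bigl(\eta+(1+\eta)K_{n,j}|x|^{n-2j}\bigr)\|f\|_j.
\end{equation}
\end{corollary}

\begin{proof}
Multiply~\eqref{eq:fe} by $c_e^{j+1}$, isolate $g_e(x)$, and bound every other value of a function $g_{e'}$ or $g_{\bar e'}$ by $\|f\|_j$. The case $x=0$ follows by continuity.
\end{proof}

\section{Application to noncongruence subgroups}

We say that a subgroup of finite index in $SL(2,\Z)$ has \emph{level $N$} if it contains every $SL(2,\Z)$-conjugate of $\smat1N01$. For a group containing $-1$, the least such $N$ is Wohlfahrt's level, the least common multiple of the cusp widths. If $\Gamma$ has level $N$, then so does $\Gamma\cap\Gamma(N)$, and we may therefore confine ourselves to subgroups of $\Gamma(N)$.

For $N\ge3$, the subgroups of $\Gamma(N)$ of level $N$ correspond to the finite unramified covers of the compact curve $X(N)$. There are infinitely many when $N\ge6$, and all except $\Gamma(N)$ are noncongruence~\cite{Wohlfahrt}. Every group of level $N\le5$ is a congruence subgroup, since $X(3)$, $X(4)$ and $X(5)$ have genus zero. Our main result is the following.

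\begin{theorem}\label{thm:level}
Let $\Gamma\subset\Gamma(N)$ have level $N$. Assume that $N\ge6$ and $k\ge11$, or that $N\ge3$ and $k\ge13$. Then
\begin{equation}\label{eq:level}
\MM_k(\Gamma)=\EE_k(\Gamma)+\sum_{\substack{\ell+m=k\\ \ell,m\ge3}}\EE_\ell(\Gamma)\,\EE_m(\Gamma(N)).
\end{equation}
In particular, $\MM_k(\Gamma)=\PP_k(\Gamma)$.
\end{theorem}

\begin{proof}
Let $f\in\Cusp_k(\Gamma)$ be orthogonal to the right hand side of~\eqref{eq:level}. Take $j=2$, and let $\VV$ be the set of primitive vectors in $\Z^2$. We will bound the value of $g$ attached by Lemma~\ref{lem:eichler}(1) to a vector $v\in\VV$ and a boundary point $t\ne[v]$. The hypotheses are preserved under conjugation by $SL(2,\Z)$, so we may assume that $v=e_1$. Write $t=a+x$ with $a\in\Z$ and $|x|\le1/2$, and put $w=(a,1)$ and $e=(v,w)$. The value in question is $g_e(x)$.

The form $f$ is orthogonal to $\Omega=\Gamma v\times\Gamma(N)w$. The $\Gamma$-orbits in $\Omega$ correspond to the $\Gamma_v$-orbits in $\Gamma(N)w$. A vector $(a',c)$ of the latter set satisfies $a'\equiv a$ and $c\equiv1\pmod N$. Since $\Gamma$ has level $N$, the orbit of $(a',c)$ contains $(a'+Nc,c)$. There are thus at most $|c|$ orbits with a given $c$, and the quantity $\eta$ of Corollary~\ref{cor:ineq} satisfies
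\[
1+\eta\le\sum_{c\equiv1\ (N)}\frac1{c^2}=\Bigl(\frac{\pi/N}{\sin(\pi/N)}\Bigr)^2=:\sigma_N.
\]
Apply that corollary and take the supremum over $v$ and $t$. This gives
\begin{equation}\label{eq:contraction}
2\|f\|_2\le\sigma_N\bigl(1+2^{4-n}K_{n,2}\bigr)\|f\|_2.
\end{equation}

For $j=2$ we have $\kappa(s)=(n-1)\bigl(n(1-s)-2\bigr)$, so
\[
K_{n,2}=1+\frac{n-1}{2n}\bigl((n-2)^2+4\bigr).
\]
It follows that $2^{4-n}K_{n,2}$ decreases for $n\ge9$. It is less than $0.77$ at $n=9$, and less than $0.31$ at $n=11$. The numbers $\sigma_N$ also decrease, with $\sigma_3=4\pi^2/27<1.47$ and $\sigma_6=\pi^2/9<1.1$. Both $1.1\times1.77$ and $1.47\times1.31$ are less than $2$. Under either hypothesis, \eqref{eq:contraction} therefore forces $\|f\|_2=0$, and so $f=0$.
\end{proof}

\section{Extension to other Fuchsian groups}

Two properties of the arcs of determinant $1$ were used above. They carry out a step of the Euclidean algorithm, and each is the only shortest arc in its set $\Omega$. For a general group, we can arrange both on a finite cover.

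\begin{theorem}\label{thm:general}
Let $\Gamma\subset SL(2,\R)$ be any discrete group of finite covolume with cusps. There exist a subgroup $\Gamma'$ of finite index and an integer $k_0$ such that $\MM_k(\Gamma)\subset\PP_k(\Gamma')$ for all $k\ge k_0$.
\end{theorem}

\begin{proof}
After passing to a torsion-free subgroup of finite index, we may assume that $\Gamma$ is a finitely generated free group. Let $\VV$ contain one orbit of cusp vectors for each cusp of $\Gamma\backslash\Half$. Proportional vectors of $\VV$ then agree up to sign.

The function $\sup_{w\in\VV}y/|L_w(z)|^2$ is $\Gamma$-invariant, positive and lower semicontinuous, and it tends to infinity at the cusps. It is therefore bounded away from zero. Suppose that $v=e_1\in\VV$, and let $t\in\R$. Taking $y$ small, we find $w=(a,c)\in\VV$ with $|L_w(t+iy)|<1$. Then $w\ne\pm v$, and $t=[w+xv]$ with $|x|=|ct-a|<1$. By conjugation, the same holds for every $v\in\VV$.

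Since $\Gamma\backslash\VV$ is finite and each $\Gamma_v$ acts cocompactly on the boundary minus $[v]$, there exist a finite set $\mathcal A$ of arcs and a number $\rho<1$ with the following property. For every $v\in\VV$, each boundary point other than $[v]$ equals $[w+xv]$ for some $(v,w)\in\Gamma\mathcal A$ and some $|x|\le\rho$. By Lemma~\ref{lem:eichler}(1), it follows that
\begin{equation}\label{eq:cover}
\|f\|_j=\max_{e\in\mathcal A}\ \sup_{|x|\le\rho}|g_e(x)|
\end{equation}
for every $j\ge2$ and every cusp form $f$ of weight at least $2j+3$.

Let $e=(v,w)\in\mathcal A$. The $\Gamma$-orbits in $\Gamma v\times\Gamma w$ are represented by pairs $(v,\delta w)$, and correspond to the double cosets $\Gamma_v\delta\Gamma_w$. By~\eqref{eq:conv}, only finitely many of these satisfy $0<|\det(v,\delta w)|\le|c_e|$. A theorem of Gitik and Rips (see~\cite{Niblo}) states that in a free group, every double coset of two finitely generated subgroups is closed in the profinite topology. So there is a normal subgroup $\Gamma'$ of finite index in $\Gamma$ that meets none of these double cosets except $\Gamma_v\Gamma_w$. We can choose the same $\Gamma'$ for all $e\in\mathcal A$. Put
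\[
\Omega_e=\bigcup_{\gamma\in\Gamma/\Gamma'}\Gamma'\gamma v\times\Gamma'\gamma w.
\]
This set is $\Gamma$-stable. Two products in the union are either equal or disjoint, so $E_{\ell,m,\Omega_e}\in\PP_k(\Gamma')$. Each arc $e'$ of $\Omega_e$ is $\Gamma$-equivalent to $(v,\delta w)$ for some $\delta\in\Gamma'$. Hence either $e'\in\Gamma e$ or $|c_{e'}|>|c_e|$.

By~\eqref{eq:conv} and dominated convergence, we can now fix $j$ so large that $\eta\le1/2$ in Corollary~\ref{cor:ineq} for each of the pairs $(e,\Omega_e)$. Let $k\ge2j+3$, and let $f\in\Cusp_k(\Gamma)$ be orthogonal to all the $\Omega_e$. By~\eqref{eq:K} and~\eqref{eq:cover},
\[
\|f\|_j\le\bigl(\tfrac12+\tfrac32k^j\rho^{k-2-2j}\bigr)\|f\|_j.
\]
For large $k$ this forces $f=0$. Thus $\EE_k(\Gamma)$ and the $E_{\ell,m,\Omega_e}$ span $\MM_k(\Gamma)$.
\end{proof}

We next determine $\PP_k(\Gamma)$ itself for a large class of groups. Fix an integer $q\ge3$, put $\lambda=2\cos(\pi/q)\in[1,2)$, and let $\Delta$ be the Hecke triangle group generated by
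\[
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad T=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}.
\]
This is $SL(2,\Z)$ for $q=3$, and it is nonarithmetic unless $q\in\{3,4,6\}$. We work with subgroups of $\Delta/\{\pm1\}$, that is, with groups containing $-1$. The arcs $(v,w)$ and $(v,-w)$ then always occur together, so that~\eqref{eq:fe} controls only a symmetrization of $g_e$. The next lemma recovers the function from its symmetrization, using the fact that its frequencies are positive.

\begin{lemma}\label{lem:reflect}
Let $R$ be a unitary operator of finite order on $\C^d$. Let $\bg:\R\to\C^d$ be continuous, with $\bg(x+\lambda)=R\bg(x)$, and assume that its Fourier series $\sum_\nu b_\nu\mathbf e(\nu x/\lambda)$ involves only $\nu>0$. If $\lambda/2<\rho<\lambda$, then
\begin{equation}
\int_{-\rho}^\rho|\bg(x)+\bg(-x)|^2\,dx\ge\Bigl(\frac{4\rho}\lambda-2\Bigr)\int_0^\lambda|\bg(x)|^2\,dx.
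\end{equation}
\end{lemma}

\begin{proof}
We have $Rb_\nu=\mathbf e(\nu)b_\nu$, so $b_\nu$ and $b_{\nu'}$ are orthogonal unless $\nu-\nu'\in\Z$. By approximation in $L^2$, we may assume that the Fourier series is finite. Normalize it so that $\int_0^\lambda|\bg|^2=1$, and put $\chi(x)=\max(0,1-|x|/\lambda)$. Since $|\bg|$ has period $\lambda$, we have $\int_\R\chi(x)|\bg(\pm x)|^2\,dx=1$.

When $\nu-\nu'\in\Z$, we have $\sin^2\pi(\nu+\nu')=\sin(2\pi\nu)\sin(2\pi\nu')$. Therefore
\begin{align*}
\int_\R\chi(x)\bigl(\bg(x),\bg(-x)\bigr)\,dx
&=\lambda\sum_{\nu,\nu'}(b_\nu,b_{\nu'})\frac{\sin^2\pi(\nu+\nu')}{\pi^2(\nu+\nu')^2}\\
&=\frac\lambda{\pi^2}\int_0^\infty s\,\Bigl|\sum_\nu b_\nu\sin(2\pi\nu)\exp(-s\nu)\Bigr|^2ds\ \ge\ 0.
\end{align*}
It follows that $\int_\R\chi(x)|\bg(x)+\bg(-x)|^2\,dx\ge2$. The intervals $(\rho,\lambda)$ and $(-\lambda,-\rho)$ are disjoint modulo $\lambda$, and $\chi\le1-\rho/\lambda$ on them. So they contribute at most $4(1-\rho/\lambda)$ to the last integral. As $\chi\le1$, the lemma follows.
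\end{proof}

\begin{theorem}\label{thm:normal}
There is a constant $k_0$, depending only on $q$, with the following property. Let $\Gamma$ be a normal subgroup of finite index in $\Delta$ that contains $-1$, and let $\Gamma^\sharp$ be the group of all elements of $\Delta$ that fix every cusp of $\Gamma\backslash\Half$. Then
\begin{equation}
\PP_k(\Gamma)=\MM_k(\Gamma^\sharp)\qquad\text{for all }k\ge k_0.
\end{equation}
\end{theorem}

\begin{proof}
Take $\VV=\Delta e_1$. The $\Gamma$-orbits in $\VV$ correspond to the cusps of $\Gamma\backslash\Half$, and they are also the $\Gamma^\sharp$-orbits. The two groups thus have the same Eisenstein series, and we may assume that $\Gamma=\Gamma^\sharp$. In other words, $G=\Delta/\Gamma$ acts faithfully on $G/U$, where $U$ is the image of $\langle T\rangle$.

The group $U\cap SUS^{-1}$ is normalized by $S$ and $T$. It is therefore a normal subgroup of $G$ contained in $U$, and so it is trivial. Thus an element of $\Delta$ that preserves both $\Gamma e_1$ and $\Gamma e_2$ lies in $\Gamma$. Put $\Omega=\Gamma e_1\times\Gamma e_2$. We have shown that distinct elements of $Y_\Omega$ lie in distinct $\Delta$-orbits.

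We claim that every arc with $|c_e|\le1$ is $\Delta$-equivalent to $(e_1,e_2)$ or $(e_1,-e_2)$. Let $\delta=\smat abcd\in\Delta$ have $0<|c|\le1$. The set $D$ of $z\in\Half$ with $|z-r\lambda|\ge1$ for all $r\in\Z$ is the union of the $\langle T\rangle$-translates of the usual fundamental domain. So $\delta D$ does not meet the interior of $D$. But $\delta$ carries the point $-d/c+i/|c|$ of $D$ to $a/c+i/|c|$. The latter point must lie on the boundary of $D$, so $|c|=1$ and $a\in\lambda\Z$. This proves the claim.

For $j\ge3$, let $\theta_j$ be the sum of $|c_e|^{-j-1/2}$ over the remaining $\Delta$-orbits of arcs. It depends only on $q$ and $j$. By the claim and~\eqref{eq:conv}, it is finite and tends to zero as $j\to\infty$.

Let $j\ge3$ be odd and $k\ge2j+3$, and suppose that $f\in\Cusp_k(\Gamma)$ is nonzero and orthogonal to $\PP_k(\Gamma)$. This space is $\Delta$-stable, so~\eqref{eq:fe} holds for each component of the vector $(f|_k\delta)_{\delta\in G}$. Write $\bg_e$ for the resulting $\C^G$-valued functions, and put $\bg=\bg_{(e_1,e_2)}$. Moving an arc by an element of $\Delta$ permutes the components of $\bg_e$. By~\eqref{eq:g}, the function $\bg$ satisfies the hypotheses of Lemma~\ref{lem:reflect}, and for every arc there is an $a\in\R$ with $|\bg_e(x)|=|\bg((a+x)/c_e)|$.

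Scale $f$ so that $\int_0^\lambda|\bg|^2=1$. Since $\lambda\ge1$, every interval $I$ satisfies $\int_I|\bg_e|^2\le|I|+|c_e|$. Fix $\rho$ with $\lambda/2<\rho<1$, and let $\|\cdot\|$ denote the norm of $L^2(-\rho,\rho)$. As $|c_e|\ge1$, we obtain $\|\bg_e\|\le2|c_e|^{1/2}$. For $0<s\le1$, we also obtain
\begin{align*}
\|x\,\bg_e(s/x)\|^2&\le s^3\int_{|u|\ge s}u^{-4}|\bg_e(u)|^2\,du\\
&\le2s^3\sum_{r\ge0}(2^rs)^{-4}\bigl(2^rs+|c_e|\bigr)\le9|c_e|/s.
\end{align*}

Both arcs $(e_1,\pm e_2)$ lie in $\Omega$. Since $j$ is odd, they contribute $\bg(x)+\bg(-x)$ to the left hand side of~\eqref{eq:fe}. Apply Minkowski's inequality to all the other terms, using $|\kappa|\le k^j$, $\int_0^1s^{-1/2}ds=2$ and $|x|^{n-2j}\le\rho^{n-2j-1}|x|$. Together with Lemma~\ref{lem:reflect}, this yields
\[
(4\rho/\lambda-2)^{1/2}\le\|\bg(x)+\bg(-x)\|\le2\theta_j+9(2+\theta_j)\,k^j\rho^{k-2j-3}.
\]
Neither outer term depends on $\Gamma$. Choosing first $j$ and then $k$ large gives a contradiction.
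\end{proof}

\begin{remark}
The group $\Gamma^\sharp/\Gamma$ is cyclic and normal in $\Delta/\Gamma$. So $\PP_k(\Gamma)=\MM_k(\Gamma)$ for $k\ge k_0$ whenever $\Delta/\Gamma$ is a nonabelian simple group, and also for $\Gamma=\Delta$. In the last case there are about $k/4$ products in even weight $k$, while $\dim\MM_k(\Delta)$ is about $(1-2/q)k/4$. For large $q$, nearly all of the products are therefore needed.
\end{remark}

\section{Partial results in low weight}\label{sec:low}

For small $k$ there are too few pairs $\ell,m\ge3$, and we allow a classical factor of weight one. For $Q\ge3$ and $c_0,a\in\Z$, Hecke~\cite{Hecke} constructed an Eisenstein series of weight one on $\Gamma(Q)$, with Fourier expansion
\begin{equation}
G_{c_0,a}(z)=\text{constant}+\sum_{\substack{c,d\in\Z,\ cd>0\\ c\equiv c_0\ (Q)}}\operatorname{sgn}(d)\,\mathbf e\Bigl(\frac{ad+cdz}Q\Bigr).
\end{equation}
The span $\EE_1(\Gamma(Q))$ of these series is stable under $SL(2,\Z)$.

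\begin{proposition}\label{prop:low}
Let $k\ge4$, and let the integer $M\ge2$ be sufficiently large in terms of $k$ alone. Let $\Gamma\subset\Gamma(N)$ have level $N\ge3$, and put $Q=M^2N$ and $\Gamma'=\Gamma\cap\Gamma(Q)$. Then
\[
\MM_k(\Gamma)\subset\EE_k(\Gamma)+\EE_{k-1}(\Gamma')\,\EE_1(\Gamma(Q)).
\]
\end{proposition}

\begin{proof}
All implied constants depend only on $k$. The space $\EE_{k-1}(\Gamma')\EE_1(\Gamma(Q))$ is $\Gamma$-stable, so it contains its own trace to $\Gamma$. If the proposition fails, some nonzero $f\in\Cusp_k(\Gamma)$ is orthogonal to this trace, and hence to the whole space. After scaling, and conjugating by $SL(2,\Z)$, we may assume that $y^{k/2}|f|$ has maximum $1$, attained at a point with $y\ge\sqrt3/2$.

Write $f=\sum a_\nu\mathbf e(\nu z)$, where $\nu$ runs over the positive elements of $N^{-1}\Z$. Parseval's identity at height $1/X$ gives
\begin{equation}\label{eq:parseval}
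\sum_{\nu\le X}|a_\nu|^2\ll X^k.
\end{equation}
Hence $\Phi(z)=\sum a_\nu\nu^{1-k}\mathbf e(\nu z)$ converges absolutely on the closed half plane. Put $\mu=\sup_\R|\Phi|$. By the maximum principle and Cauchy's estimates, $\Phi^{(r)}(z)\ll\mu y^{-r}$ for $r\le k-1$. Since $\Phi^{(k-1)}=(2\pi i)^{k-1}f$, our normalization shows that $\mu\gg1$.

For $y\le1$, Taylor's formula about $t+i$ gives
\[
\Phi'(t+iy)\ll\mu+\int_y^1s^{k-3}s^{-k/2}\,ds\ll\mu y^{-1/2}.
\]
Integrating along three sides of a square, we deduce that
\begin{equation}\label{eq:holder}
\Phi(t)-\Phi(t')\ll\mu|t-t'|^{1/2}\qquad(t,t'\in\R,\ |t-t'|\le1).
\end{equation}

Now let $a\in\Z$, and let $b_\nu$ be the Fourier coefficients of $G_{M,-a}$. Unfolding the first factor in $\langle f,E_{k-1,\Gamma'e_1}G_{M,-a}\rangle=0$ gives $\sum a_\nu\overline{b_\nu}\nu^{1-k}=0$. The series converges absolutely, by~\eqref{eq:parseval} and the divisor bound. A term of $G_{M,-a}$ has its frequency in $N^{-1}\Z$ exactly when $M$ divides $d$. Replacing $(c,d)$ by $(Mc,Md)$, we obtain
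\[
\sum_{\substack{cd>0\\ c\equiv1\ (MN)}}\operatorname{sgn}(d)\,\mathbf e\Bigl(\frac{ad}{MN}\Bigr)\,a_{cd/N}\,(cd/N)^{1-k}=0.
\]
The terms with $c=1$ add up to $\Phi(a/M)$. Therefore
\[
|\Phi(a/M)|\le\sum_\tau\sum_{d\ge1}|a_{\tau d}|(\tau d)^{1-k},
\]
where $\tau=|c|/N$ runs over the numbers $rM\pm1/N$ with $r\ge1$.

If $\tau d\le X$, then one of $\tau,d$ is at most $\sqrt X$. Fix that variable, and apply the Cauchy--Schwarz inequality and~\eqref{eq:parseval} to the sum over the other one. This gives
\[
\sum_{\tau d\le X}|a_{\tau d}|\ll X^{k/2}\sum_{r\le\sqrt X}(X/r)^{1/2}\ll X^{k/2+3/4}.
\]
Every $\tau d$ is at least $M/2$, so dyadic summation yields $\Phi(a/M)\ll M^{7/4-k/2}\le M^{-1/4}$. Combining this with~\eqref{eq:holder} and $\mu\gg1$, we find that $\mu\ll\mu M^{-1/4}$. This is impossible for large $M$.
\end{proof}

\begin{corollary}
There is an absolute constant $C$ such that every modular form of weight $k\ge4$, on any subgroup $\Gamma\subset SL(2,\Z)$ of finite index and level $N$, is a linear combination of products of at most two Eisenstein series on $\Gamma\cap\Gamma(CN)$.
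\end{corollary}

\begin{proof}
The group $\Gamma\cap\Gamma(3N)$ has level $3N$. Apply Theorem~\ref{thm:level} to it if $k\ge13$, and apply Proposition~\ref{prop:low} with a single $M$ if $4\le k\le12$. We can take $C=3M^2$.
\end{proof}

Two questions remain. The first is whether weights $4\le k\le10$ can be treated without raising the level, when factors of weights $1$ and $2$ are allowed. The second is whether the corollary holds in weights $2$ and $3$, as it does for congruence subgroups if the level is unrestricted~\cite{RX}. In those weights, \eqref{eq:parseval} no longer gives the absolute convergence used in Proposition~\ref{prop:low}, and a different argument seems to be required.

\end{document}
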